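\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\p}{\partial}
\newcommand{\bt}{{\bf t}}
\DeclareMathOperator{\res}{res}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.} }{\hfill$\Box$\par\medskip}

\begin{document}
\begin{center}
{\large\bf Theta functions solving the BKP equation and Prym varieties}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We solve the analogue of Novikov's problem for the BKP equation. If the theta function of an indecomposable principally polarized abelian variety satisfies this single equation, then it is a tau function of the whole BKP hierarchy. The variety is a Prym variety, unless it has an involution which fixes the directions of the flows. In all cases the solution is given by a curve with involution and by pure spinors of finitely many neutral fermions attached to the fixed points. No assumption on the singularities of the theta divisor or on abelian subvarieties is made.
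\end{abstract}

\section{Theta function solutions}

The BKP hierarchy \cite{DJKM4} has tau functions of several kinds. Orlov \cite{O} constructed the hypergeometric ones, which are series in projective Schur functions, and found linear equations and Pfaffian formulae for them. Theta functions of Prym varieties give quasi-periodic ones \cite{DJKM5}. It is natural to ask which theta functions occur. For the KP equation the answer was conjectured by Novikov and proved by Shiota \cite{Sh1}: only those of Jacobians. For the BKP equation there were partial results under additional assumptions \cite{BD}, \cite{Sh2}, \cite{Tai}, and it was known that the literal analogue of Novikov's conjecture is false; see the introduction of \cite{GK}. Prym varieties were later characterized by other linear problems, namely by the two-dimensional Schr\"odinger equation \cite{K2} and by its discrete version \cite{GK}. For the Schr\"odinger operator and coverings with more than two ramification points see \cite{She}.

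Here we settle the question for the BKP equation itself. The main results are Propositions \ref{P1} and \ref{P2}. Propositions \ref{P3} and \ref{P4} describe all solutions, including those which do not come from a principally polarized Prym variety. The induction on the theta divisor follows the idea of Arbarello and De Concini \cite{AD}, and the use of the motion of poles follows Krichever \cite{K1}. As in the KP case \cite{Sh1}, \cite{Ma}, \cite{ACP}, the main difficulty is the part of the theta divisor which is invariant under the first flow. It is treated in Lemma \ref{L2}.

\subsection{BKP hierarchy, theta functions and Prym varieties \cite{DJKM4}, \cite{BL}, \cite{B}}

Let $\bt=(t_1,t_3,\dots)$ be the higher times, finitely many of them being nonzero. Indices of times are always odd. We write $x=t_1$, $k=1/z$ and $[z]=(z,z^3/3,z^5/5,\dots)$. A function $\tau$ is a BKP tau function if
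\begin{equation}\label{bil}
\res_{z=0}\ \tau(\bt-2[z])\,\tau(\bt'+2[z])\,e^{\sum(t_j-t'_j)k^j}\frac{dz}{z}=\tau(\bt)\tau(\bt').
\end{equation}
Its wave function is $w(\bt,z)=e^{\sum t_jk^j}\tau(\bt-2[z])/\tau(\bt)$. Two standard consequences of (\ref{bil}) are the BKP equation in Hirota form and a linear equation:
\begin{equation}\label{std}
(D_1^6-5D_1^3D_3-5D_3^2+9D_1D_5)\,\tau\cdot\tau=0,\qquad
\p_{t_3}w=\left(\p_x^3+6(\p_x^2\log\tau)\,\p_x\right)w .
\end{equation}

Throughout, $(X,\Theta)$, $X=\C^g/\Lambda$, is an {\em indecomposable} principally polarized abelian variety, and $\theta$ is a theta function with divisor $\Theta$, for instance that of Riemann. Thus
\begin{equation}\label{mult}
\theta(Z+\lambda)=e^{\ell_\lambda(Z)+c_\lambda}\theta(Z),\qquad\lambda\in\Lambda,
\end{equation}
with linear forms $\ell_\lambda$. We put $\theta_c(Z)=\theta(Z+c)$. For $Y\in\C^g$ we denote by $\p_Y$ and $D_Y$ the ordinary and the Hirota derivative along $Y$. The preimage of $\Theta$ in $\C^g$ is also denoted by $\Theta$.

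The divisor $\Theta\subset X$ is irreducible and is not invariant under any nonzero translation. By a theorem of Ein and Lazarsfeld \cite{EL} it is {\em normal}. The cohomology sequence of restriction to $\Theta$ gives
\begin{equation}\label{H0}
H^0(\Theta,\mathcal O(\Theta))=\{\p_Y\theta\}\cong\C^g,\qquad
H^0(\Theta,\mathcal O(\Theta-c))=\C\,\theta_c\quad(c\notin\Lambda),
\end{equation}
where $\Theta-c$ is the divisor of $\theta_c$.

Let $\Gamma$ be a smooth connected projective curve with Jacobian $J$, and let $\sigma$ be an involution of $\Gamma$ with $2m\ge2$ fixed points. Glue these points in pairs to get a nodal curve $\Gamma_0$. By \cite[\S3]{B}, the subgroup $(1-\sigma)J(\Gamma_0)$ is an abelian variety, and the polarization induced on it from $J$ is twice a principal polarization $\Xi$. In this paper a {\em Prym variety} means this principally polarized variety. For $m=1$ it is the classical Prym variety of a double covering ramified at two points. For $m>1$ it is a limit of classical ones.

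\subsection{BKP equation for theta functions}

Fix vectors $U\ne0$ and $V$. A prime denotes $\p_U$, and $u=(\log\theta)''$. At the points $Z\in\Theta$ where $\theta'\ne0$ we define functions $u_j$, $v$, $\nu$ by
\begin{equation}
u(Z+sU)=-\frac1{s^2}+u_0+u_1s+u_2s^2+\cdots,\qquad v=-\frac{\p_V\theta}{\theta'},\qquad \nu=v+6u_0 .
\end{equation}
A dot denotes the vector field $\p_V+v\,\p_U$, which is tangent to $\Theta$.

Suppose that we are given convergent series
\begin{equation}\label{series}
a(z)=-2\sum_jU_j\frac{z^j}{j},\qquad
\log\varepsilon(z_1,z_2)=4\sum_{i,j}q_{ij}\frac{z_1^iz_2^j}{ij},\qquad q_{ij}=q_{ji},\quad q_{1j}=0,
\end{equation}
where $U_j\in\C^g$ and $i,j$ are odd. Then we put
\begin{equation}\label{tau}
\tau_Z(\bt)=e^{\frac12\sum q_{ij}t_it_j}\,\theta\Big(Z+\sum t_jU_j\Big).
\end{equation}
The corresponding wave function is
\begin{equation}\label{wave}
w=\varepsilon(z,z)^{1/2}\,e^{\sum t_j\Omega_j(z)}\,\frac{\theta(Z+\sum t_jU_j+a(z))}{\theta(Z+\sum t_jU_j)},
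\qquad \Omega_j=k^j-2\sum_iq_{ij}\frac{z^i}{i}.
\end{equation}

\begin{prop}\label{P1}
The following conditions on $U\neq 0$ and $V$ are equivalent.

{\rm(A)} For some $W\in\C^g$ and $d\in\C$ the BKP equation holds:
\begin{equation}\label{BKP}
(D_U^6-5D_U^3D_V-5D_V^2+9D_UD_W+d)\,\theta\cdot\theta=0 .
\end{equation}

{\rm(B)} For some $c\notin\Lambda$ and $k,\Omega\in\C$ one has
$\left(D_V+\Omega-(D_U+k)^3\right)\theta_c\cdot\theta=0$.

{\rm(C)} On the theta divisor one has
\begin{equation}\label{pole}
\dot\nu=12\,\nu u_1+36\,u_3 .
\end{equation}

{\rm(D)} There are series (\ref{series}) with $U_1=U$, $U_3=V$ such that $\tau_Z$ satisfies (\ref{bil}) for every $Z$.
\end{prop}

\begin{prop}\label{P2}
The variety $(X,\Theta)$ is a Prym variety if and only if (\ref{BKP}) holds for some $U\ne0,V,W,d$ such that no automorphism of $(X,\Theta)$ of order two fixes both $U$ and $V$.

In particular, suppose that $-1$ is the only automorphism of order two, as is the case when $X$ is simple. Then $\theta$ solves the BKP equation with some $U\ne0$ if and only if $(X,\Theta)$ is a Prym variety.
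\end{prop}

Here an automorphism is a group automorphism which preserves the polarization. The last subsection shows that the condition on automorphisms cannot be omitted.

\medskip\noindent{\bf Remark.} Condition (B) says that the Kummer variety of $X$ has one degenerate quadrisecant plane. Thus Proposition \ref{P1} also contains the BKP counterpart of Krichever's theorem on flexes \cite{K1}. For elliptic solutions, (\ref{pole}) is the equation of motion found by Rudneva and Zabrodin \cite{RZ}.

\medskip\noindent{\bf Remark.} The normalization of $\theta$ plays no role. If $\theta$ is multiplied by the exponential of a quadratic polynomial, then a constant $h$ is added to $u$. After the change $V\to V+6hU$, the function $\nu$, the dot and equation (\ref{pole}) remain the same.

\subsection{The linear equation and the motion of poles}

Take $Z\in\Theta$ with $\theta'(Z)\neq0$ and restrict all functions to $Z+xU+yV$. Let $x_0(y)$ be the zero of $\theta$ near $x=0$, and put $s=x-x_0(y)$. Then $dx_0/dy=v$, and the dot is $d/dy$. Poles and residues in this subsection are taken at $s=0$. We put
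\begin{equation}
H=\p_y-\p_x^3-6u\,\p_x .
\end{equation}
From the definition of Hirota derivatives one has
\begin{equation}\label{Hpsi}
H\Big(e^{kx+\Omega y}\,\frac{\theta_c}{\theta}\Big)=e^{kx+\Omega y}\,\frac{\left(D_V+\Omega-(D_U+k)^3\right)\theta_c\cdot\theta}{\theta^2}.
\end{equation}

\begin{lemma}\label{L1}
{\rm(i)} Each of the conditions {\rm(A)}, {\rm(B)} implies {\rm(C)}.

{\rm(ii)} Assume {\rm(C)}. Let $\psi(x,y,z)$ have at most a simple pole. Suppose that $H\psi=z^ne^{kx+\Omega y}r(x,y,z)$, where $\Omega(z)=k^3+O(1)$ and $s^2r$ is holomorphic near $x=y=z=0$. Then $\res r(x,y,0)=0$.

{\rm(iii)} If $\psi,\tilde\psi$ have at most simple poles and $H\psi=H\tilde\psi=0$, then $\res(\psi\tilde\psi'-\tilde\psi\psi')=0$.
\end{lemma}

\begin{proof}
Put $F=\log\theta$. After division by $2\theta^2$, equation (\ref{BKP}) reads
\[
u''''+30uu''+60u^3-5F_{xxxy}-30uF_{xy}-5F_{yy}+9(\p_WF)'+d/2=0 .
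\]
Derivatives in $x$ have no residue, while
\[
\res uu''=-12u_3,\quad \res u^3=3u_3-6u_0u_1,\quad \res uF_{xy}=2vu_1-\dot u_0,\quad \res F_{yy}=-\dot v .
\]
The total residue is $5(\dot\nu-12\nu u_1-36u_3)$. Thus (A) implies (C).

Let $\psi=\sum_{n\ge-1}\psi_ns^n$. Then $H\psi=\sum_{n\ge-2}f_ns^n$, where
\begin{gather*}
f_{-2}=\nu\psi_{-1}+6\psi_1,\qquad f_{-1}=\dot\psi_{-1}+12\psi_2+6u_1\psi_{-1},\\
f_1=\dot\psi_1-2\nu\psi_2-6u_1\psi_1+6u_3\psi_{-1}.
\end{gather*}
Therefore
\begin{equation}\label{rel}
6f_1-\dot f_{-2}+\nu f_{-1}+6u_1f_{-2}=(12\nu u_1+36u_3-\dot\nu)\,\psi_{-1}.
\end{equation}
Under (B), formula (\ref{Hpsi}) gives a solution of $H\psi=0$ with $\psi_{-1}\ne0$ at a general point of $\Theta$. Thus (B) implies (C).

In (ii) write $r=\sum_{j\ge-2} r_js^j$. Up to the common factor $z^ne^{kx_0+\Omega y}$ we have
\[
6f_1=k^3r_{-2}+3k^2r_{-1}+O(k),\qquad \dot f_{-2}=k^3r_{-2}+O(k),\qquad f_{-1},\,f_{-2}=O(k).
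\]
By (\ref{rel}), $3k^2r_{-1}=O(k)$, which is the assertion.

In (iii) the residue equals $2(\psi_{-1}\tilde\psi_1-\psi_1\tilde\psi_{-1})$. It vanishes because $f_{-2}=0$ for both functions.
\end{proof}

\subsection{Invariant divisors and division on the theta divisor}

Let $X_U\subset X$ be the abelian subvariety which is the Zariski closure of $\C U$. The set
\begin{equation}
\Sigma=\{Z:\ \theta(Z+xU)=0\ \text{for all }x\}
\end{equation}
is a proper subvariety of $\Theta$, invariant under $X_U$. Its components of codimension one in $\Theta$ will be called {\em invariant divisors}. Let $\I$ be the ideal of entire functions $f$ on $\C^g$ such that the restriction of $f/\theta'$ to $\Theta$ has no pole along any invariant divisor. It contains $\theta$ and $\theta'$. We do not need to exclude invariant divisors. It will be enough to know that the flows preserve $\I$.

\begin{lemma}\label{L2}
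{\rm(i)} If $\p_Y\theta\in\I$, then $\p_Y\I\subset\I$. In particular $\p_U\I\subset\I$.

{\rm(ii)} Condition {\rm(C)} implies $\p_V\theta\in\I$.
\end{lemma}

\begin{proof}
Write $\C^g=L_1\oplus L_2$ and $Z=Z_1+Z_2$, where $L_1$ is the tangent space of $X_U$. An invariant divisor has the form $L_1\times S$, where $S$ has codimension two in $L_2$. Let $Z_1^0+Z_2^0$ be a general point of it. Since $\Theta$ is normal, $d\theta\ne0$ at this point. Hence $\mu(Z_2)=\theta(Z_1^0+Z_2)$ can be completed to local coordinates $(\mu,\beta,\zeta)$ on $L_2$ in which $S=\{\mu=\beta=0\}$.

The function $\theta$ does not vanish identically on $L_1\times\{\mu=0\}$, because $\theta'\not\equiv0$ on $\Theta$. So for some $r\ge1$
\begin{equation}
\theta=\mu F+\beta^rG,
\end{equation}
where $F,G$ are holomorphic for all $Z_1$ and for $Z_2$ near $Z_2^0$, the function $G$ does not depend on $\mu$, and $G|_{\beta=0}\not\equiv0$. Moving $Z_2^0$ along $S$ we may assume $G(\cdot,Z_2^0)\not\equiv0$. At $Z_1=Z_1^0$ we have $F=1$ and $G=0$. Put
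\[
\varphi=G/F,\qquad \varphi_0=\varphi(\cdot,Z_2^0).
\]
The functions $F(\cdot,Z_2^0)$ and $G(\cdot,Z_2^0)$ have the same multipliers with respect to $\Lambda\cap L_1$. Hence $\varphi_0$ is a nonconstant meromorphic function on $X_U$. Since $\C U$ is Zariski dense in $X_U$, we have $\varphi_0'\not\equiv0$.

At a point of the invariant divisor where $F\ne0$ and $\varphi'\ne0$ we have an equality of local ideals
\begin{equation}\label{ideal}
(\theta,\theta')=(\mu+\beta^r\varphi,\ \beta^r\varphi')=(\mu,\beta^r).
\end{equation}
A function lies in $\I$ exactly when its germs at such points, for all invariant divisors, lie in (\ref{ideal}). As $\mu'=\beta'=0$, the ideal (\ref{ideal}) is preserved by $\p_U$. If it contains $\p_Y\theta$, then it also contains $\p_Y\theta'=(\p_Y\theta)'$, so it is preserved by $\p_Y$. This proves (i).

To prove (ii) put $c=\mu/\beta^r$ and denote $\p_V$ by a subscript. Near a point as above, and for $\beta\neq0$, the equation of $\Theta$ is $c+\varphi=0$. We apply the dot to it twice:
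\begin{equation}\label{twice}
c_V+\varphi_V+v\varphi'=0,\qquad
c_{VV}+\varphi_{VV}+2v\varphi_V'+v^2\varphi''+\dot v\varphi'=0 .
\end{equation}
For $Z\in\Theta$ we have
\[
u(Z+sU)=\p_s^2\log\big[F(Z+sU)\,(\varphi(Z+sU)-\varphi(Z))\big].
\]
Thus the $u_j$ are restrictions of functions holomorphic in a full neighborhood of our point. Now (\ref{pole}) gives
\begin{equation}\label{vdot}
\dot v=O(1+|v|).
\end{equation}

Substitute $\mu=c\beta^r$. Then $c_V$ and $c_{VV}$ become Laurent series in $\beta$, with finite polar parts, whose coefficients are polynomials in $c$. The formula $c_V=\mu_V\beta^{-r}-rc\,\beta_V\beta^{-1}$ shows that the polar part of $c_V$ has degree at most one in $c$. If this polar part is zero, then $v$ is bounded by (\ref{twice}), as required.

Suppose that it is not zero. After moving $Z_2^0$ along $S$ once more, its leading coefficient at $Z_2^0$ is a nonzero polynomial $\gamma(c)$ of degree at most one. Let $\beta\to0$ on $\Theta$, keeping $\zeta$ and a general $Z_1$ fixed. Then $c\to-\varphi_0(Z_1)$ and $c_V\to\infty$. By (\ref{twice}) and (\ref{vdot}), the ratio $c_{VV}/c_V^2$ tends to $-\varphi_0''/\varphi_0'^2$. In particular the limit is finite. Comparing the leading terms of the Laurent series, we obtain the identity
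\begin{equation}\label{ode}
\frac{\varphi_0''}{\varphi_0'^2}=\frac{P(\varphi_0)}{\gamma(-\varphi_0)^2}\qquad\text{on }X_U,
\end{equation}
where $P$ is a polynomial.

Let $c_0$ be defined by $\gamma(-c_0)=0$, or be arbitrary if $\gamma$ is constant. Consider $f=(\varphi_0-c_0)/\varphi_0'$. No prime divisor of $X_U$ is everywhere tangent to $U$. So along any zero or pole of a function, $\p_U$ lowers the order of that function by exactly one. It follows that $f$ vanishes along all zeros and poles of $\varphi_0-c_0$. A pole of $f$ along any other prime divisor would be a zero of $\varphi_0'$. It would then be a pole of the left hand side of (\ref{ode}) but not of the right hand side. Hence $f$ is holomorphic on $X_U$ and has zeros, so $f=0$. This is impossible, since $\varphi_0$ is not constant.
\end{proof}

\begin{lemma}\label{L3}
Let $R\in\I$ have the same multipliers as $\theta\,\theta_c$, and let $\kappa\in\C$. Suppose that for every $Z$ the function $e^{\kappa x}(R/\theta^2)(Z+xU)$ has no residue at the simple zeros of $\theta(Z+xU)$. Then, for some $h\in\C$ and $Y\in\C^g$,
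\[
R=(D_UD_Y+h)\,\theta\cdot\theta\quad\text{if }c=0,\qquad
R=h\,(D_U+\kappa)\,\theta_c\cdot\theta\quad\text{if }c\notin\Lambda .
\]
\end{lemma}

\begin{proof}
Near a point of $\Theta\setminus\Sigma$ take linear coordinates $(x,\zeta)$ with $\p_x=\p_U$. Choose a small disc in $x$ such that $\theta\neq0$ on its boundary for all small $\zeta$. For general $\zeta$ the zeros of $\theta$ in the disc are simple. Hence $e^{\kappa x}R/\theta^2$ has a primitive in $x$ near the boundary circle, for general $\zeta$ and by continuity for all $\zeta$. We may take it to be holomorphic in $(x,\zeta)$, and we write it as $f/\theta$.

For general $\zeta$ the function $f$ extends holomorphically to the disc. So its negative Laurent coefficients vanish identically, and $f$ is holomorphic near our point. Thus $e^{\kappa x}R=\theta f'-f\theta'$, and $R/\theta'$ is regular on $\Theta\setminus\Sigma$.

Since $R\in\I$ and $\Theta$ is normal, $R/\theta'$ is regular on the whole of $\Theta$. By (\ref{H0}), the function $R$ agrees on $\Theta$ with $D_UD_Y\theta\cdot\theta$ in the first case, and with $h(D_U+\kappa)\theta_c\cdot\theta$ in the second case. The difference is divisible by $\theta$, so it is a constant multiple of $\theta\,\theta_c$. In the second case the constant is zero, because $e^{\kappa x}\theta_c/\theta$ has nonzero residues while its derivative has none.
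\end{proof}

\subsection{The wave function and the higher times}

In Lemmas \ref{L4} and \ref{L5} we assume (C).

\begin{lemma}\label{L4}
There are unique power series $Y(z^2)=\sum Y_nz^{2n}$ and $h(z^2)=\sum h_nz^{2n}$ such that $a(z)=-2(zU+z^3Y)$ and $\Omega(z)=k^3+zh$ satisfy
\begin{equation}\label{flex}
\left(D_V+\Omega-(D_U+k)^3\right)\theta_{a}\cdot\theta=0 .
\end{equation}
These series converge, and $Y_0=V/3$. Moreover $\theta_{a(z)}\in\I$ for small $z$.
\end{lemma}

\begin{proof}
First let $Y,h$ be independent variables. Shift the argument in (\ref{flex}) by $-a/2$, and put $\delta=zD_U+z^3D_Y$. The left hand side becomes $zG$, where
\[
zG=\left[(zh-3kD_U^2)\cosh\delta+(D_U^3+3k^2D_U-D_V)\sinh\delta\right]\theta\cdot\theta .
\]
Here $G$ is a holomorphic function of $(z^2,Y,h)$. It takes values in the finite-dimensional space of entire functions with the multipliers of $\theta^2$, and
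\[
G|_{z=0}=(3D_UD_Y+h-D_UD_V)\,\theta\cdot\theta .
\]
The linear map $(Y,h)\mapsto(3D_UD_Y+h)\theta\cdot\theta$ is injective, as one sees by restriction to $\Theta$. This gives uniqueness. Let $\Pi$ be a projection onto the image of this map. By the implicit function theorem, the equation $\Pi G=0$ has a holomorphic solution $Y(z^2),h(z^2)$ with $Y_0=V/3$, $h_0=0$.

Substitute this solution and write $G=\sum G_nz^{2n}$. Then
\begin{equation}\label{Gn}
G_n=(3D_UD_{Y_n}+h_n)\,\theta\cdot\theta+R_n ,
\end{equation}
where $R_n$ is a polynomial in $D_U,D_V,D_{Y_0},\dots,D_{Y_{n-1}}$ applied to $\theta\cdot\theta$.

We show by induction that $G_n=0$ and $\p_{Y_n}\I\subset\I$. Assume this for all smaller indices. By Lemma \ref{L2}, all derivatives of $\theta$ which occur in $R_n$ lie in $\I$. Thus $R_n\in\I^2$ and $G_n\in\I$. By (\ref{Hpsi}) and Lemma \ref{L1}(ii), the function $G_n/\theta^2$ has no residues at the simple zeros of $\theta$. Lemma \ref{L3} gives $G_n=\Pi G_n=0$. Now (\ref{Gn}) reads $6\,\theta'\,\p_{Y_n}\theta=R_n$ on $\Theta$. Since $R_n\in\I^2$, we get $\p_{Y_n}\theta\in\I$, and Lemma \ref{L2}(i) completes the induction.

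Finally, all Taylor coefficients of $\theta_{a(z)}$ in $z$ lie in $\I$. By (\ref{ideal}), so does their sum.
\end{proof}

\begin{lemma}\label{L5}
Put $a_i=a(z_i)$ and $k_i=1/z_i$. There is a function $\varepsilon$ of the form (\ref{series}) such that
\begin{equation}\label{Fay}
(D_U+k_2-k_1)\,\theta_{a_2}\cdot\theta_{a_1}
=\frac{z_1-z_2}{z_1+z_2}\,\varepsilon(z_1,z_2)\,(D_U+k_1+k_2)\,\theta_{a_1+a_2}\cdot\theta .
\end{equation}
\end{lemma}

\begin{proof}
Let $R_-$ be the left hand side, and put $R_+=(D_U+k_1+k_2)\theta_{a_1+a_2}\cdot\theta$. By Lemma \ref{L4} we have $R_-\in\I$, and $e^{(k_1+k_2)x}R_-/\theta^2$ is the Wronskian, at $y=0$, of two solutions of $H\psi=0$. For small nonzero $z_1\ne-z_2$ we have $a_1+a_2\notin\Lambda$. So Lemmas \ref{L1}(iii) and \ref{L3} show that $R_-/R_+$ does not depend on $Z$.

The function $z_1z_2R_\pm$ is holomorphic and vanishes for $z_1\pm z_2=0$. It equals $(z_1\pm z_2)(\theta^2+O(z))$. This gives (\ref{Fay}) with a holomorphic symmetric $\varepsilon$ such that $\varepsilon(0,0)=1$. The substitution $z_1\to-z_1$ followed by $Z\to Z+a_1$ interchanges $R_+$ and $R_-$. Hence $\log\varepsilon$ is odd in each variable.

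For $z_1\to0$ and $f=\theta_{a_2}$ we have
\[
R_\pm=\pm\left(k_1f\theta-(f\theta)'\right)+k_2f\theta+O(z_1).
\]
Therefore $R_-/R_+=-1+2k_2z_1+O(z_1^2)$. This means that $\varepsilon=1+O(z_1^2)$, that is, $q_{1j}=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
By (\ref{std}) and (\ref{wave}), condition (D) implies (A) and (B). By Lemma \ref{L1} each of these implies (C).

Assume (C), and define $\tau=\tau_Z$ by means of Lemmas \ref{L4} and \ref{L5}. Then (\ref{Fay}) is the differential Fay identity for $\tau$. Such identities are known to imply the hierarchy, cf.\ \cite{Tak}; we give the short argument. We work at points where $\tau(\bt)\neq0$. Put $w=w(\bt,z)$, $w_2=w(\bt,z_2)$ and $\tilde w=w(\bt-2[z_2],z)$, where $|z_2|<|z|$. Identity (\ref{Fay}) with $z_1=z$ says that $w\,\p_xw_2-w_2\,\p_xw=\p_x(w_2\tilde w)$. Equivalently,
\begin{equation}\label{gen}
\tilde w-w=-2(\rho+\p_x)^{-1}\p_xw,\qquad \rho=\p_x\log w_2=z_2^{-1}+O(z_2).
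\end{equation}
The coefficient of $z_2^n$ in $(\rho+\p_x)^{-1}\p_x$ is a differential operator $\pm\p_x^n+\cdots$ without a term of order zero. Expanding (\ref{gen}) in $z_2$ and using induction, we obtain the following fact.

\smallskip
$(*)$ {\em Each derivative of $w$ of positive order in the times is a finite combination of the $\p_x^nw$, $n\ge1$, with coefficients independent of $z$.}
\smallskip

Put $\langle f\rangle=\frac1{2\pi i}\oint f(z)\,w(\bt,-z)\,dz/z$. Clearly $\langle w\rangle=1$. The integrand of $\langle\tilde w\rangle$ is
\[
\frac{z-z_2}{z(z+z_2)}\cdot\frac{\tau(\bt-2[z]-2[z_2])\,\tau(\bt+2[z])}{\tau(\bt-2[z_2])\,\tau(\bt)} .
\]
Its residues at $0$ and at $-z_2$ are $-1$ and $2$, so $\langle\tilde w\rangle=1$. By (\ref{gen}) and induction, $\langle\p_x^nw\rangle=0$ for $n\ge1$. By $(*)$ and the Taylor formula, $\langle w(\bt',\cdot)\rangle=1$ for $\bt'$ near $\bt$. This is (\ref{bil}).
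\end{proof}

\subsection{Curves with involution and neutral fermions at the fixed points}

Let $\Gamma$ be a smooth connected projective curve with an involution $\sigma$ whose fixed points are $P_0,\dots,P_{2m-1}$, $m\ge1$. Let $a:\Gamma\to X$ be a nonconstant morphism with $a(P_0)=0$ and $a\circ\sigma=-a$. It induces homomorphisms
\[
a_*:J\to X,\qquad b:X\to J,\quad b(Z)=a^*\left(\mathcal O(\Theta-Z)\otimes\mathcal O(\Theta)^{-1}\right).
\]
Here $-b$ is the adjoint of $a_*$ with respect to the principal polarizations. We call $(\Gamma,\sigma,P_0,a)$ a {\em Prym datum} if
\begin{equation}\label{datum}
b\,a_*=\sigma-1 .
\end{equation}
Equivalently, the pull-back of $\Theta$ to $J$ has the class corresponding to the endomorphism $1-\sigma$. We put $A=a_*J$ and denote by $L\subset\C^g$ the tangent space of $A$.

Fix lifts of the $P_i$ to the universal covering $\tilde\Gamma$, and denote them by the same letters. Lift $a$ and $\sigma$ so that $a(P_0)=0$ and $\sigma P_0=P_0$. For a deck transformation $\gamma$ we have $a(\gamma p)=a(p)+\lambda$ with $\lambda=\lambda(\gamma)\in\Lambda$.

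The ratio
\[
\frac{\theta(Z+a(p)+a(p'))}{\theta(Z+a(p))\,\theta(Z+a(p'))}
\]
is a meromorphic section of a line bundle on $\Gamma\times\Gamma$. By (\ref{datum}), this bundle restricts to $\mathcal O(\sigma p'-p')$ on $\Gamma\times\{p'\}$. It is trivial on $\{P_0\}\times\Gamma$. By the seesaw principle the inverse bundle has a section $E(p,p')$ whose divisor is the diagonal minus the graph of $\sigma$. As a function on $\tilde\Gamma\times\tilde\Gamma$ it satisfies
\begin{equation}\label{Emult}
E(\gamma p,p')=e^{-\ell_\lambda(a(p'))}E(p,p'),
\end{equation}
and the same rule holds in the second variable. The function $E(p,P_0)$ is constant, and we normalize it to be $1$. Since $E$ is determined up to a factor by its divisor and multipliers,
\begin{equation}\label{Esym}
E(p',p)=-E(p,p'),\qquad E(\sigma p,p')=E(p,p')^{-1}.
\end{equation}

Take a local coordinate $z$ at $P_0$ with $\sigma^*z=-z$. By (\ref{Esym}),
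\[
E=\frac{z_1-z_2}{z_1+z_2}\,\varepsilon(z_1,z_2),
\]
where $\log\varepsilon$ is symmetric and odd in each variable. The expansions of $a$ and $\log\varepsilon$ define $U_j$ and $q_{ij}$, and the vectors $U_j$ span $L$. The formula $\log E(p,z)=-2\sum\Omega_j(p)z^j/j$ continues the series $\Omega_j$ of (\ref{wave}) to functions on $\tilde\Gamma$. They are holomorphic outside the preimage of $P_0$, and
\begin{equation}\label{Omono}
\Omega_j(\gamma p)=\Omega_j(p)-\ell_\lambda(U_j).
\end{equation}
Replacing $z$ by $1/\Omega_1$ we achieve $q_{1j}=0$. In this way a Prym datum defines functions (\ref{tau}), up to a rescaling of $z$.

Extend $\lambda\mapsto\ell_\lambda$ to $\C^g$ by real linearity, and introduce the operators
\begin{equation}
(T_ef)(Z)=\exp(-\ell_e(Z))\,f(Z+e),\qquad T_eT_{e'}=\exp(-\ell_{e'}(e))\,T_{e+e'} .
\end{equation}
The operators $T_\lambda$, $\lambda\in\Lambda$, commute, and $\theta$ is their common eigenfunction. Put $e_i=a(P_i)\in L$ and $T_i=T_{e_i}$. In particular $T_0=1$.

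For $i\ge1$ we have $\sigma P_i=\gamma P_i$ with $\lambda(\gamma)=-2e_i$. Then (\ref{Emult}), (\ref{Esym}) and $E(P_i,P_0)=1$ give
\begin{equation}\label{EPi}
E(P_i,p)=\exp\left(-\ell_{e_i}(a(p))\right),\qquad \Omega_j(P_i)=-\ell_{e_i}(U_j).
\end{equation}
The equality $E(P_i,P_j)=-E(P_j,P_i)$ now becomes an anticommutation relation:
\begin{equation}\label{anti}
T_iT_j+T_jT_i=0,\qquad 1\le i<j\le 2m-1 .
\end{equation}

\begin{prop}\label{P3}
The functions $\tau_Z$ defined by a Prym datum are BKP tau functions for all $Z$ if and only if
\begin{equation}\label{spinor}
\sum_{i=1}^{2m-1}(T_i\theta)(Z+Y)\,(T_i^{-1}\theta)(Z)=\theta(Z+Y)\,\theta(Z),\qquad Z\in\C^g,\quad Y\in L .
\end{equation}
\end{prop}

\begin{proof}
Let $\omega(p)=2\,d_pE(p,p')|_{p'=p}$. This differential is holomorphic away from the fixed points. By (\ref{Emult}) it has the multiplier $\exp(-\ell_\lambda(2a(p)+\lambda))$. In an odd coordinate at $P_i$ we have $E=\frac{z_1-z_2}{z_1+z_2}\varepsilon_i$ with $\varepsilon_i$ holomorphic, and so $\omega=\varepsilon_i(z,z)\,dz/z$. For $i\ge1$ formula (\ref{EPi}) gives $\varepsilon_i(0,0)=-\exp(-\ell_{e_i}(e_i))$.

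Put $Y=\sum t_jU_j$. By (\ref{mult}) and (\ref{Omono}) the differential
\[
\eta=\theta(Z+Y+a(p))\,\theta(Z-a(p))\,e^{\sum t_j\Omega_j(p)}\,\omega(p)
\]
is single valued on $\Gamma\setminus\{P_0\}$. By (\ref{wave}), the identity (\ref{bil}) for all $Z$ means that $\res_{P_0}\eta=\theta(Z+Y)\theta(Z)$ for all $Z$ and $\bt$. For $i\ge1$ we have
\[
\res_{P_i}\eta=-\exp(-\ell_{e_i}(Y+e_i))\,\theta(Z+Y+e_i)\,\theta(Z-e_i)=-(T_i\theta)(Z+Y)\,(T_i^{-1}\theta)(Z).
\]
It remains to use that the sum of all residues is zero.
\end{proof}

\subsection{The spectral curve}

\begin{prop}\label{P4}
Let $U,V$ satisfy the conditions of Proposition \ref{P1}. Then the tau functions constructed there are defined by a Prym datum, and this datum satisfies (\ref{spinor}).
\end{prop}

\begin{proof}
The curve is obtained from a finite-dimensional orbit in the usual way, cf.\ \cite{Mu}, \cite{Sh1}. Put $\psi=\theta(Z+a(z))/\theta(Z)$ and $\nabla_j=\p_{U_j}+\Omega_j(z)$. For $Z\notin\Theta$ let $M_Z\subset\C((z))$ be the span of the series $\nabla_1^n\psi=k^n+\cdots$, $n\ge0$. By $(*)$ it contains the result of applying any monomial in the $\nabla_j$ to $\psi$.

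Let $\mathcal R$ be the algebra generated by all finite sums $\sum c_j\Omega_j$ with $\sum c_jU_j=0$. Such a sum equals $\sum c_j\nabla_j$, so $\mathcal RM_Z\subset M_Z$. Among the generators there is one with a pole of each sufficiently large odd order. Therefore $\mathcal R\psi$ has finite codimension in $M_Z$.

If $f\in\mathcal R$ has a pole of order $n>0$, then $M_Z$ and $\mathcal R$ are free $\C[f]$-modules of rank $n$. Thus the field of fractions of $\mathcal R$ is the function field of a smooth projective curve $\Gamma$, and $f$ has degree $n$ on $\Gamma$. The embedding into $\C((z))$ defines a point $P_0$ with local coordinate $z$. It is the only pole of $f$. The generators of $\mathcal R$ are odd, so $z\to-z$ defines an involution $\sigma$ of $\Gamma$. Some nonzero element of $\C[f]$ multiplies $M_Z$ into $\mathcal R\psi$. Hence
\begin{equation}\label{bounded}
\psi^{-1}M_Z\subset\C(\Gamma),\quad\text{with poles of bounded order at each point other than }P_0 .
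\end{equation}

Next we show that $a$ extends to $\Gamma$. By (\ref{bounded}), the function
\[
u(Z+a(z))=u(Z)+\frac{\nabla_1^2\psi}{\psi}-\Big(\frac{\nabla_1\psi}{\psi}\Big)^2
\]
is rational on $\Gamma$ for each $Z\notin\Theta$. The translates of $u$ separate the points of $X$, since the polar divisor $2\Theta$ of $u$ has no stabilizer. By the Noetherian property, finitely many translates define a map which is birational onto its image. After a further general translation this map is an embedding of a Zariski neighborhood of $0$. Its composition with $a(z)$ is rational on $\Gamma$. So $a(z)$ is the germ of a morphism $a:\Gamma\to X$, and $a\circ\sigma=-a$.

The equality
\begin{equation}\label{logder}
\frac{\nabla_j\psi}{\psi}=\Omega_j(p)+\p_{U_j}\log\theta(Z+a(p))-\p_{U_j}\log\theta(Z)
\end{equation}
continues $\Omega_j$ to a meromorphic function on $\tilde\Gamma$ with monodromy (\ref{Omono}). Suppose it has a pole at a point $p$ not lying over $P_0$. Choose $Z$ with $\theta(Z)\theta(Z+a(p))\ne0$. Then $\nabla_j^n\psi/\psi$ has a pole of order at least $n$ at $p$ for every $n$, contrary to (\ref{bounded}). So there are no such poles.

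Multiply (\ref{logder}) by a holomorphic differential $\eta=\sum_{n\ge1}\eta_nz^{n-1}dz$ and sum the residues. If $p_l(Z)$ are the zeros of $\theta(Z+a(p))$ on $\Gamma$, we obtain
\[
\p_{U_j}\sum_l\int^{p_l(Z)}\eta=\eta_j .
\]
The left hand side is the value on $\eta$ of the image of $U_j$ under the linear map which lifts $b$. Hence the value of $b(a(p))$ on $\eta$, for $p$ near $P_0$, is
\[
-2\sum_{j\ \rm odd}\eta_j\frac{z^j}{j}=\int_p^{\sigma p}\eta .
\]
This proves (\ref{datum}).

Finally, our $\Omega_j$ and the function $\Omega_j$ defined by this Prym datum have the same monodromy and the same poles. Both are $k^j+O(z)$ at $P_0$. So they coincide, and the coefficients $q_{ij}$ coincide too. Proposition \ref{P3} now gives (\ref{spinor}).
\end{proof}

\subsection{Characterization of Prym varieties}

Put $J_+=(1+\sigma)J$. A $\sigma$-invariant line bundle on $\Gamma$ is represented by an invariant divisor. Therefore every element of $\ker(1-\sigma)\subset J$ is congruent modulo $J_+$ to an element
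\begin{equation}\label{PS}
P_S=\sum_{i\in S}(P_i-P_0),\qquad S\subset\{0,\dots,2m-1\},\quad |S|\ \text{even}.
\end{equation}
Also $2(P_i-P_0)\in J_+$. For a Prym datum we have $J_+\subset\ker a_*\subset\ker(1-\sigma)$.

By (\ref{anti}), the products $\prod_{i\in S}T_i$ and $\prod_{i\in S'}T_i$ for even sets $S,S'$ commute up to the sign $(-1)^{|S\cap S'|}$. Since the $T_\lambda$, $\lambda\in\Lambda$, commute, we get
\begin{equation}\label{even}
P_S,\,P_{S'}\in\ker a_*\quad\Longrightarrow\quad|S\cap S'|\ \text{is even}.
\end{equation}

Now let the fixed points be glued in pairs $\{P_i,P_{i'}\}$, and let $(\mathcal P,\Xi)$ be the Prym variety. The involution acts trivially on the kernel of $J(\Gamma_0)\to J$. So $1-\sigma$ induces a surjection $\phi:J\to\mathcal P$. Since $(1-\sigma)^2=2(1-\sigma)$, the class of $\phi^*\Xi$ corresponds to $1-\sigma$.

Let $K\subset J$ be generated by $J_+$ and by all $P_i-P_{i'}$. The natural action of $\sigma$ on $\mathcal O(P_i-P_{i'})$ has equal signs at the two points of every pair, so it is compatible with any gluing of the fibres. Hence $\phi(K)=0$.

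\begin{proof}[Proof of Proposition \ref{P2}]
Suppose that (\ref{BKP}) holds and that no automorphism of order two fixes $U$ and $V$. Take the Prym datum of Proposition \ref{P4}. The endomorphism $N=-a_*b$ is self-adjoint. By (\ref{datum}) we have $Na_*=2a_*$ and $N^2=2N$. Hence $N-1$ is an automorphism of $(X,\Theta)$ with square $1$. It is the identity on $A$, so it fixes $U$ and $V$. By assumption $N-1=1$, which gives $A=X$.

Therefore $Z+Y$ and $Z$ in (\ref{spinor}) are independent variables. The functions $T_i\theta$ are common eigenfunctions of the $T_\lambda$. As the polarization is principal, different points $a(P_i)\in X$ give different systems of eigenvalues. So (\ref{spinor}) forces each point in the list $a(P_0),\dots,a(P_{2m-1})$ to occur at least twice. By (\ref{even}), applied to the sets $\{i,l\}$ and $\{j,l\}$, no point occurs three times. Thus $a$ divides the fixed points into pairs, and $K\subset\ker a_*$ for this pairing.

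If $P_S\in\ker a_*$, then $S$ is a union of pairs by (\ref{even}), so $P_S\in K$. Hence $X=J/K$, and $\phi$ induces a surjection $X\to\mathcal P$. The pull-back of $\Xi$ under this map is the class of $\Theta$, because both classes pull back to $1-\sigma$ on $J$. Both polarizations are principal, so the map is an isomorphism.

Conversely, let $(X,\Theta)=(\mathcal P,\Xi)$. Then $a(p)=\phi(p-P_0)$ is a Prym datum with $A=X$, and $e_i-e_{i'}\in\Lambda$ for every pair. Let us check (\ref{spinor}). The partner of $P_0$ contributes $\theta(Z+Y)\theta(Z)$, since $\theta$ is an eigenfunction of $T_{0'}$. For any other pair, $\theta$ is an eigenfunction of $T_i^{-1}T_{i'}$, with an eigenvalue $h$ say. This operator anticommutes with $T_i$. Therefore
\[
T_{i'}\theta=h\,T_i\theta,\qquad T_{i'}^{-1}\theta=-h^{-1}\,T_i^{-1}\theta ,
\]
and the two terms cancel. By Proposition \ref{P3} we obtain (D), and hence (\ref{BKP}), with $U=U_1$, $V=U_3$. Here $U\ne0$, because the map $b(a(p))=\sigma p-p$ has nonzero derivative at $P_0$.

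Let $\iota$ be an automorphism which fixes $U$ and $V$. By the second remark after Proposition \ref{P2}, we may assume that $\theta$ was taken to be the canonical theta function of the Appell--Humbert theorem \cite{BL}. Then $\theta\circ\iota$ is a translate of $\theta$ multiplied by the exponential of an affine function. The series $a(z)$ and $\Omega_3(z)$ satisfy (\ref{flex}) by (\ref{std}). Hence $\iota^{-1}a(z)$ and $\Omega_3(z)$ satisfy it as well. The uniqueness in Lemma \ref{L4} gives $\iota a=a$. Since $a(\Gamma)$ generates $X$, we get $\iota=1$.
\end{proof}

\subsection{Pure spinors, exceptional solutions and Pfaffian formulae}

Let us explain the meaning of (\ref{spinor}) for an arbitrary Prym datum. Let $\Lambda_0\subset L$ be the lattice of all $\lambda(\gamma)$, so that $L/\Lambda_0=J/J_+$. Let $\mathcal S_Z$ be the space of holomorphic functions on $Z+L$ on which the $T_\lambda$, $\lambda\in\Lambda_0$, have the same eigenvalues as on $\theta$.

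Comparison of (\ref{EPi}) with the multipliers of $E$ shows that the $T_i$ commute with these $T_\lambda$. Moreover $2e_i\in\Lambda_0$. So suitable multiples $\phi_i$ of the $T_i$ act on $\mathcal S_Z$ as neutral fermions:
\begin{equation}
[\phi_i,\phi_j]_+=2\delta_{ij},\qquad 1\le i,j\le 2m-1 .
\end{equation}
Hence $\dim\mathcal S_Z$ is a positive multiple of $2^{m-1}$. Its square is the order of the kernel of the polarization of $J/J_+$, which is at most $2^{2m-1}$ by (\ref{PS}). Thus $\dim\mathcal S_Z=2^{m-1}$, and $\mathcal S_Z$ is the spinor module.

For the restriction $f$ of $\theta$ to $Z+L$, condition (\ref{spinor}) reads
\begin{equation}\label{Cartan}
\sum_{i=1}^{2m-1}\phi_if\otimes\phi_if=f\otimes f .
\end{equation}
This is Cartan's equation, whose nonzero solutions are the pure spinors \cite{C}, \cite{KL}. It is the finite-dimensional version of (\ref{bil}). For $m\le3$ every nonzero spinor is pure, since the groups ${\rm Spin}(3)=SL(2)$ and ${\rm Spin}(5)=Sp(4)$ act transitively on nonzero spinors. Propositions \ref{P1}, \ref{P3} and \ref{P4} now give

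\begin{prop}\label{P5}
The function $\theta$ solves the BKP equation (\ref{BKP}) with some $U\ne0$ if and only if $X$ has a Prym datum for which the restriction of $\theta$ to every translate of $L$ is a pure spinor or zero. The last condition holds automatically if $\sigma$ has at most six fixed points.
\end{prop}

For $m\ge4$ and $A\neq X$, we do not describe the varieties satisfying (\ref{Cartan}) more explicitly.

\medskip\noindent{\bf Remark.} Let $X$ contain an elliptic curve $\Gamma$ with $\Theta\cdot\Gamma=2$; compare \cite{BD}. Its inclusion, with $\sigma=-1$, is a Prym datum with $m=2$, so $\theta$ solves the BKP equation. These varieties depend on $1+g(g-1)/2$ parameters, while Prym varieties depend on at most $3g$. For $g\ge7$ the general one is indecomposable and is not even a limit of Prym varieties. Thus the condition on automorphisms in Proposition \ref{P2} is necessary.

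\medskip\noindent{\bf Remark.} The Wick theorem, which gives the Pfaffian formulae for hypergeometric tau functions in \cite{O}, applies to every BKP tau function. Therefore the single equation (\ref{BKP}) implies, for every even $n$ and all $p_1,\dots,p_n\in\tilde\Gamma$, the addition formula
\begin{equation}
\frac{\theta\left(Z+\sum_ia(p_i)\right)}{\theta(Z)}\prod_{i<j}E(p_i,p_j)
={\rm Pfaff}\left(E(p_i,p_j)\,\frac{\theta(Z+a(p_i)+a(p_j))}{\theta(Z)}\right)_{i,j=1}^n .
\end{equation}

\begin{thebibliography}{99}

\bibitem{DJKM4} E. Date, M. Jimbo, M. Kashiwara, T. Miwa, Transformation groups for soliton equations IV. A new hierarchy of soliton equations of KP-type, Physica D 4 (1982) 343--365.

\bibitem{O} A. Yu. Orlov, Hypergeometric functions related to Schur Q-polynomials and BKP equation, Theor. Math. Phys. 137 (2003) 1574--1589.

\bibitem{DJKM5} E. Date, M. Jimbo, M. Kashiwara, T. Miwa, Quasi-periodic solutions of the orthogonal KP equation, Publ. RIMS 18 (1982) 1111--1119.

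\bibitem{Sh1} T. Shiota, Characterization of Jacobian varieties in terms of soliton equations, Invent. Math. 83 (1986) 333--382.

\bibitem{BD} A. Beauville, O. Debarre, Sur le probl\`eme de Schottky pour les vari\'et\'es de Prym, Ann. Scuola Norm. Sup. Pisa 14 (1987) 613--623.

\bibitem{Sh2} T. Shiota, Prym varieties and soliton equations, in: Infinite-dimensional Lie algebras and groups, Adv. Ser. Math. Phys. 7, World Scientific, 1989, 407--448.

\bibitem{Tai} I. A. Taimanov, Secants of Abelian varieties, theta functions, and soliton equations, Russian Math. Surveys 52 (1997) 147--218.

\bibitem{GK} S. Grushevsky, I. Krichever, Integrable discrete Schr\"odinger equations and a characterization of Prym varieties by a pair of quadrisecants, Duke Math. J. 152 (2010) 317--371.

\bibitem{K2} I. Krichever, A characterization of Prym varieties, Int. Math. Res. Not. (2006), Art. ID 81476.

\bibitem{She} O. K. Sheinman, 2-dimensional finite-gap Schr\"odinger operator and double coverings of curves with two or more ramification points, arXiv:2605.18388.

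\bibitem{AD} E. Arbarello, C. De Concini, Another proof of a conjecture of S. P. Novikov on periods of abelian integrals on Riemann surfaces, Duke Math. J. 54 (1987) 163--178.

\bibitem{K1} I. Krichever, Integrable linear equations and the Riemann--Schottky problem, in: Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006, 497--514.

\bibitem{Ma} G. Marini, A geometrical proof of Shiota's theorem on a conjecture of S. P. Novikov, Compositio Math. 111 (1998) 305--322.

\bibitem{ACP} E. Arbarello, G. Codogni, G. Pareschi, Characterizing Jacobians via the KP equation and via flexes and degenerate trisecants to the Kummer variety: an algebro-geometric approach, J. Reine Angew. Math. 777 (2021) 251--271.

\bibitem{BL} C. Birkenhake, H. Lange, Complex abelian varieties, 2nd ed., Springer, 2004.

\bibitem{B} A. Beauville, Prym varieties and the Schottky problem, Invent. Math. 41 (1977) 149--196.

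\bibitem{EL} L. Ein, R. Lazarsfeld, Singularities of theta divisors and the birational geometry of irregular varieties, J. Amer. Math. Soc. 10 (1997) 243--258.

\bibitem{RZ} D. Rudneva, A. Zabrodin, Dynamics of poles of elliptic solutions to the BKP equation, J. Phys. A 53 (2020) 075202.

\bibitem{Tak} K. Takasaki, Dispersionless Hirota equations of two-component BKP hierarchy, SIGMA 2 (2006) 057.

\bibitem{Mu} M. Mulase, Cohomological structure in soliton equations and Jacobian varieties, J. Differential Geom. 19 (1984) 403--430.

\bibitem{C} C. Chevalley, The algebraic theory of spinors, Columbia University Press, 1954.

\bibitem{KL} V. Kac, J. van de Leur, The geometry of spinors and the multicomponent BKP and DKP hierarchies, CRM Proc. Lecture Notes 14 (1998) 159--202.

\end{thebibliography}
\end{document}
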